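\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumitem}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{algorithm}[thm]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mD}{\mathcal D}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\termdefine}[1]{\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{An asymptotic formula for random greedy hypergraph matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random greedy algorithm builds a matching in a hypergraph by choosing disjoint edges uniformly at random until it is stuck. We show that for fixed $k\geq 3$, on \textit{every} $D$-regular $k$-uniform hypergraph with $N$ vertices and bounded codegrees, it leaves
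\[
(1+o(1))\,N\,((k-1)D)^{-1/(k-1)}
\]
vertices uncovered, with high probability as $D\to\infty$. The constant is the same for all such hypergraphs. We assume no relation between $N$ and $D$, and no expansion, pseudorandomness or stability. The proof has two stages. In the first, a nonlinear potential function controls the degrees in mean square until they are bounded. In the second, the same potential controls the exact equations of the algorithm on a tree. For example, the toroidal $n$-queens process of Luria and Simkin stops with $(3^{-1/3}+o(1))n^{2/3}$ empty rows.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

A matching in a hypergraph is a set of pairwise disjoint edges. The \termdefine{random greedy algorithm} builds one by repeatedly choosing an edge uniformly at random from those disjoint from all earlier choices, until no such edge remains.

Let $Z(H)$ be the number of vertices of $H$ that the algorithm leaves uncovered. The problem of determining $Z(H)$ includes the triangle removal process and the greedy construction of partial designs and partial transversals. It also includes the first phase of the $n$-queens construction of Luria and Simkin \cite{LS}. There the vertices are the $4n$ rows, columns and toroidal diagonals of the board, and the edges are the squares. They showed that the algorithm typically places about $n-n^{1-10^{-4}}$ queens or more, which was enough for their enumeration.

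A heuristic predicts the answer. Let $H$ be $k$-uniform and $D$-regular, with $N$ vertices. Give the edges independent uniform priorities in $[0,1]$ and examine them in increasing order. If at time $t$ the vertices were uncovered independently with probability $p(t)$, we would have $p'=-Dp^k$, and so $p(1)=(1+(k-1)D)^{-1/(k-1)}$. The difficulty is that the degrees fluctuate and the fluctuations feed on one another, while the prediction has to hold until no edge is left.

Spencer \cite{Sp} and R\"odl and Thoma \cite{RT} proved that $Z(H)=o(N)$ when the codegrees are $o(D)$. Alon, Kim and Spencer \cite{AKS} used a different algorithm to show that a regular linear hypergraph has a matching missing $O(ND^{-1/(k-1)})$ vertices, with an extra factor $\log^{3/2}D$ when $k=3$. They conjectured that the random greedy algorithm attains the same exponent. After work of Wormald \cite{Wo}, Bennett and Bohman \cite{BB} proved the bound $N(L/D)^{1/(2(k-1))+o(1)}$ for codegrees at most $L=D/(\log N)^{\omega(1)}$, and explained why this is a natural barrier. The predicted exponent was established for triangle removal by Bohman, Frieze and Lubetzky \cite{BFL}, and for the removal of strictly balanced hypergraphs by Joos and K\"uhn \cite{JK}. The leading constant was reached very recently, for triangle removal in \cite{OA}. The result closest to ours is due to Keevash \cite{Ke}, who proved the heuristic formula for hypergraphs that satisfy, among other conditions, a stability assumption.

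We show that when the codegrees are bounded, the formula always holds.

\begin{thm}\label{thm:main}
Fix $k\geq3$ and $L\geq1$. Let $H$ be a $k$-uniform hypergraph on $N$ vertices with codegrees at most $L$ and all degrees $D+o(\sqrt D)$, where $D\to\infty$. Then
\[
\E\left|\frac{Z(H)}{N\,((k-1)D)^{-1/(k-1)}}-1\right|\to0 .
\]
\end{thm}

Thus both the exponent and the constant are independent of the structure of $H$. The number of vertices may be arbitrarily large in terms of $D$, and $H$ may have many short cycles or be close to disconnected. For $k=3$ the term $o(\sqrt D)$ cannot be replaced by $O(\sqrt D)$ (see Section \ref{sec:conclusion}). Here are some special cases; \ref{itm:triangles} is the constant found in \cite{OA}.

\begin{cor}
The following hold with high probability.
\begin{enumerate}
\item The random greedy toroidal $n$-queens process places $n-(3^{-1/3}+o(1))n^{2/3}$ queens.
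\item In any Latin square of order $n$, a random greedy partial transversal has $n-(1+o(1))\sqrt{n/2}$ cells.
\item In any Steiner triple system of order $n$, a random greedy matching misses $(1+o(1))\sqrt n$ points.
\item\label{itm:triangles} The triangle removal process on $K_n$ ends with $(1+o(1))n^{3/2}/(2\sqrt2)$ edges.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} with $(k,N,D,L)$ equal to $(4,4n,n,2)$, $(3,3n,n,1)$, $(3,n,\frac{n-1}2,1)$ and $(3,\binom n2,n-2,1)$, respectively.
\end{proof}

The first stage of the proof applies to arbitrary codegrees and gives the following.

\begin{thm}\label{thm:codegree}
For every $k\geq3$ there are $C,\gamma>0$ such that every $k$-uniform hypergraph $H$ on $N$ vertices with codegrees at most $L$ and degrees $D\pm\gamma\sqrt{DL}$ satisfies
\[
\E Z(H)\leq CN(L/D)^{1/(k-1)}.
\]
\end{thm}

Theorem \ref{thm:codegree} allows repeated edges, and in that generality it is best possible up to the value of $C$. To see this, repeat each edge of a regular linear hypergraph $L$ times and apply Theorem \ref{thm:main}.

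We now outline the proof. The analyses in \cite{BB,BFL,JK} control every degree, and the last two show that errors correct themselves by tracking large families of extension counts. We control the degrees only in mean square. The relative degree errors $z$ have drift $-Bz$, where $B$ is the normalized adjacency matrix of the remaining hypergraph. In a regular hypergraph the eigenvalues of $B$ are at least $-1$, which limits how fast the mean square of $z$ can grow. When $k=3$ this limit equals the rate at which the random fluctuations grow anyway, so there is nothing to spare. We deal with this in three steps.

In Section \ref{sec:potential} we construct a potential that grows no faster than the fluctuations, even where the hypergraph is far from regular. In Section \ref{sec:early} we show that the early fluctuations nearly avoid the unstable directions. In Section \ref{sec:noise} we subtract the later fluctuations from $z$ and apply the potential to the remainder. This device is borrowed from the work of Da Prato and Debussche \cite{DD} on stochastic PDEs. These steps take us to bounded degree. The remaining hypergraph is then locally a tree, and in Section \ref{sec:tree} we use the same potential on the tree recursion. Independent tree models of greedy algorithms go back to \cite{Sp} (see also \cite{GG}), and an independent model is central in \cite{Ke}. The one external result we use is Theorem \ref{thm:CHK}.

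\subsection{Notation and terminology}

The \termdefine{codegree} of two distinct vertices is the number of edges containing both, and a hypergraph is \termdefine{linear} if its codegrees are at most $1$. In Theorem \ref{thm:main} edges are not repeated. A \termdefine{walk} of length $j$ is a sequence $v_0,e_1,v_1,\ldots,e_j,v_j$ in which $v_{i-1},v_i$ are distinct vertices of the edge $e_i$. Its \termdefine{support} is $e_1\cup\dots\cup e_j$.

For a function $F$ on the vertices and a set $S$ we put $F(S)=\sum_{x\in S}F_x$. Products and powers of such functions are taken pointwise. The indicator of $S$ is $\one_S$, the constant function is $\one$, and $|F|_m$ is the usual $\ell^m$ norm. The expression $b\pm c$ stands for a number within $c$ of $b$, and $x_+=\max(x,0)$.

\section{The algorithm in continuous time}\label{sec:setup}

Until Section \ref{sec:tree} we assume only the hypotheses of Theorem \ref{thm:codegree}. We use a constant $U$ that is large in terms of $k$, and a constant $K$ that is large in terms of $U$. We take $\gamma$ and $L/D$ to be small in terms of both. The letter $C$ denotes constants that depend only on $k$ and on the exponents of the norms involved. Constants written $C_U$ may also depend on $U$.

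For $s\geq0$ set
\[
p=e^{-s},\qquad d=Dp^{k-1},\qquad \nu=L/d=\nu_0e^{(k-1)s}.
\]
These are the predicted proportion of uncovered vertices, the predicted degree, and the scale of the variance of the normalized degrees. Let $s_K$ be the time at which $\nu=1/K$, and let $p_K=p(s_K)$.

\begin{algorithm}\label{alg:rga}\hfill
\begin{itemize}
\item Set $V_0=V(H)$. At time $s$, let $G_s$ be the subhypergraph induced by $V_s$.
\item Select each edge of $G_s$ at rate $1/d$.
\item When an edge is selected, add it to the matching and delete its vertices from $V_s$.
\end{itemize}
\end{algorithm}

The selected edges are distributed as in the random greedy algorithm. We follow Algorithm \ref{alg:rga} until time $s_K$.

In Section \ref{sec:tree} the vertices and edges will carry positive weights $q_v$ and $q_e$, so we include weights in the definitions. \textit{Until then all weights equal $1$}, and sums run over the vertices and edges of $G_s$. Define
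\begin{equation}\label{eq:defs}
y_v=\frac1{dq_v}\sum_{e\ni v}q_e,\qquad z_v=y_v-1,\qquad (BF)_v=\frac1{dq_v}\sum_{e\ni v}q_eF(e\setminus v),
\end{equation}
and
\[
\norm F_m=\Big(\frac1{Np}\,\E\sum_vq_v|F_v|^m\Big)^{1/m},\qquad M=\frac1{Np}\sum_vq_v .
\]
Note that $B\one=(k-1)y$ and $\E M=\norm\one_1$. With unit weights $B$ is a symmetric matrix with entries in $[0,\nu]$.

Let $v\in S\subseteq V_s$. The codegree bound gives
\begin{equation}\label{eq:hit}
\begin{split}
d^{-1}|\{f\in G_s: f\cap S\neq\emptyset\}|&=y(S)\pm|S|^2\nu,\\
d^{-1}|\{f\in G_s: f\cap S\neq\emptyset,\ v\notin f\}|&=y(S\setminus v)\pm|S|^2\nu .
\end{split}
\end{equation}

Suppose $F_v$ is defined as long as $v\in V_s$. Write $\dot F_v$ for its derivative between selections, and $\Delta_fF_v$ for its jump if an edge $f\not\ni v$ is selected. Its \termdefine{drift} and \termdefine{variance rate} are
\[
\mD F_v=\dot F_v+\frac1d\sum_{f\not\ni v}\Delta_fF_v,\qquad \mQ F_v=\frac1d\sum_{f\not\ni v}(\Delta_fF_v)^2.
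\]
The vertex $v$ is deleted at rate $y_v$, so
\begin{equation}\label{eq:generator}
\frac{\mathrm d}{\mathrm ds}\E\sum_vF_v=\E\sum_v(\mD F_v-y_vF_v).
\end{equation}
We have $\mD(F^2)=2F\,\mD F+\mQ F$. If the jumps of $F$ are at most $k\nu$ in size and $m$ is even, then by Taylor's theorem
\begin{equation}\label{eq:taylor}
\mD(F^m)\leq mF^{m-1}\mD F+C(F^{m-2}+\nu^{m-2})\mQ F .
\end{equation}

For the degrees we have $\dot y=(k-1)y$ and $0\leq-\Delta_fy_v\leq(B\one_f)_v\leq k\nu$. Applying \eqref{eq:hit} to each edge at $v$, and using $d^{-1}\sum_f\one_f=y$, we obtain
\begin{equation}\label{eq:drift}
\mD y=-Bz+\rho,\qquad|\rho|\leq k^2\nu y,\qquad\mQ y\leq k\nu\,By .
\end{equation}
Finally, \eqref{eq:generator} with $F=\one$ gives
\begin{equation}\label{eq:mass}
\frac{\mathrm d}{\mathrm ds}\norm\one_1\leq\norm z_1 .
\end{equation}

The next two lemmas collect bounds that hold as long as the process is roughly on course.

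\begin{lem}\label{lem:moments}
Suppose $\norm\one_1\leq2$ throughout $[0,s]$. Then the following hold at time $s$.
\begin{enumerate}
\item $\norm y_m\leq C$ for every $m\geq1$.
\item $\norm{BF}_m\leq C\norm F_{m'}$ for every random function $F$ and all $1\leq m<m'$.
\end{enumerate}
\end{lem}

\begin{proof}
The jumps of $y$ are negative, so $\mD(y^m)\leq m(k-1)y^m$. Also $(m(k-1)+2)y^m-y^{m+1}\leq C$ for all $y\geq0$. By \eqref{eq:generator}, the derivative of $\norm y_m^m$ is therefore at most $2C-\norm y_m^m$. This proves (a).

By Jensen's inequality, $|BF|^m\leq((k-1)y)^{m-1}B|F|^m$. The measure $q_vB_{vu}$ on pairs of vertices is symmetric, and its marginals are $(k-1)q_vy_v$. Choose $1<r<m'/m$ and let $r'$ be the conjugate exponent. H\"older's inequality for this measure gives
\[
\norm{BF}_m^m\leq C\,\norm{y^{1+(m-1)r'}}_1^{1/r'}\,\norm{y|F|^{mr}}_1^{1/r}.
\]
Now (b) follows from (a) and one more application of H\"older's inequality.
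\end{proof}

\begin{lem}\label{lem:trace}
Let $s\leq s_K$, and suppose $\norm\one_1\leq2$ and $\norm z_2\leq C_U\nu^{1/2}$ throughout $[0,s]$. Then at time $s$
\[
\E\tr B^4\leq CN\nu_0+C_UNp\,\nu^{3/2}.
\]
\end{lem}

\begin{proof}
The quantity $d^4\tr B^4$ counts closed walks with four edges $e_1,\ldots,e_4$. Call such a walk \termdefine{generic} if consecutive edges share exactly one vertex and opposite edges are disjoint.

Up to rotation, a walk that is not generic has $|e_1\cap e_2|\geq2$ or $e_1\cap e_3\neq\emptyset$. In the first case choose the intersecting pair $e_2,e_3$, and in the second choose the pair $e_1,e_3$. In both cases there are at most $CL^2$ ways to complete the walk. So these walks contribute at most $C\nu^2\sum_vy_v^2$ to $\tr B^4$, which is at most $CNp\nu^2$ in expectation.

Let $T$ be the contribution of the generic walks. Three consecutive steps of a closed walk leave at most $CL$ choices for the rest. Hence the walks whose support contains a given vertex $x$ contribute at most $C\nu(B^3\one)_x$ to $T$. In particular $T(0)\leq CN\nu_0$. The support $S$ of a generic walk has $4(k-1)$ vertices, so by \eqref{eq:hit} the walk is destroyed at rate $4(k-1)+z(S)\pm C\nu$. The factor $d^{-4}$ grows at rate $4(k-1)$. By Lemma \ref{lem:moments},
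\[
\frac{\mathrm d}{\mathrm ds}\E T\leq C\nu\,\E\sum_x(|z_x|+\nu)(B^3\one)_x\leq C_UNp\,\nu^{3/2}.
\]
Since $p\nu^{3/2}$ grows exponentially at rate at least $2$, integrating proves the lemma.
\end{proof}

\section{A potential function}\label{sec:potential}

The natural potential is $\sum_vz_v^2$. Its drift contains the cubic term $\sum_vz_v^3$, which we cannot afford when $k=3$. We compensate by adding a smoothed version of $|z_v|$. Define
\[
\theta(x)=\frac1{\max(1+x,\,1/5)}.
\]

\begin{lem}\label{lem:edge}
There is a continuously differentiable $\phi:\R\to\R$ with $x^2\leq\phi(x)\leq Cx^2$ and $|\phi'(x)|\leq C|x|$, such that for all $x_1,\ldots,x_k\in\R$ with sum $S$,
\begin{equation}\label{eq:edge}
\sum_{i=1}^k\Big[\big(1+(k-2)\theta(x_i)\big)\phi(x_i)+\phi'(x_i)(S-x_i)\Big]\geq0 .
\end{equation}
\end{lem}

\begin{proof}
For $\tau>0$ let $h_\tau$ be Huber's function \cite{Hu}, which equals $x^2/(2\tau)$ for $|x|\leq\tau$ and $|x|-\tau/2$ otherwise. Let $\delta\in(0,1)$ be small in terms of $k$. Define $\psi(x)$ and $\Omega(x)$ by averaging $h_\tau(x)$ and $(|x|-\tau)_+$, respectively, over $\tau\in[0,\delta]$ with density $2\tau/\delta^2$. For $0\leq x\leq\delta$ this gives $\psi(x)=x^2/\delta-x^3/(3\delta^2)$ and $\Omega(x)=x^3/(3\delta^2)$. For $x\geq\delta$ it gives $\psi(x)=x-\delta/3$ and $\Omega(x)=x-2\delta/3$. Hence, for $x\geq0$,
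\begin{equation}\label{eq:psi}
x-\delta\leq\psi(x)\leq\min(x,x^2/\delta),\qquad\Omega(x)\geq x-\delta,\qquad\Omega(x)\geq\tfrac13\min(x,x^3/\delta^2).
\end{equation}
We take $\phi(x)=x^2+\psi(x)$.

Let $b_1,\ldots,b_j$ be the positive entries among the $x_i$, and let $-a_1,\ldots,-a_n$ be the others, so that $j+n=k$. Put $b=\sum b_i$ and $a=\sum a_i$. For a function $h$ define
\[
\Lambda(h)=\sum_i\big[(k-1)h(x_i)+h'(x_i)(S-x_i)\big].
\]
The left side of \eqref{eq:edge} is $\Sigma\coloneqq\Lambda(\phi)+(k-2)\sum_i(\theta(x_i)-1)\phi(x_i)$. For the quadratic part of $\phi$ we have $\Lambda(x^2)=2S^2+(k-3)\sum x_i^2$.

For $h_\tau$, write $\chi_i=h_\tau'(x_i)\in[-1,1]$, $\omega_i=(|x_i|-\tau)_+$ and $X=\sum\chi_i$. Then
\[
x_i=(\tau+\omega_i)\chi_i,\qquad 2h_\tau(x_i)-x_i\chi_i=\omega_i,\qquad h_\tau(x_i)\geq\omega_i .
\]
Therefore
\[
\Lambda(h_\tau)=(k-3)\sum_ih_\tau(x_i)+\sum_i\omega_i+SX\geq\sum_i\omega_i(k-2+\chi_iX).
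\]
If $\omega_i>0$ then $|\chi_i|=1$, so $\chi_iX\geq1-n$ when $x_i>0$, and $\chi_iX\geq1-j$ when $x_i<0$. Averaging over $\tau$ gives
\[
\Lambda(\psi)\geq(j-1)\sum_i\Omega(b_i)+(n-1)\sum_i\Omega(a_i).
\]

For $x>0$ put $\ell(x)=(1-\theta(x))\phi(x)=x\phi(x)/(1+x)$. By \eqref{eq:psi} we have $\ell(x)\leq\min(x^2,2x^3/\delta)$. In particular $(k-3)x^2-(k-2)\ell(x)\geq-\ell(x)$. Combining these estimates,
\begin{equation}\label{eq:Sigma}
\begin{split}
\Sigma\geq{}&2(b-a)^2-\sum_i\ell(b_i)+(j-1)\sum_i\Omega(b_i)+(n-1)\sum_i\Omega(a_i)\\
&+(k-2)\sum_i(\theta(-a_i)-1)\phi(a_i).
\end{split}
\end{equation}
Only the second term can be negative, and it is at least $-b^2$. So we are done if $j=0$ or $b\geq4a$. Assume from now on that $j,n\geq1$ and $b<4a$. Let $a_*=\max a_i$ and $c=1/(6k(4k)^3)$, and take $\delta\leq c$.

Suppose first that $a_*\leq c$. By \eqref{eq:psi}, for all $x>0$,
\[
\min(x^2,x^3/\delta)=\max(x,\delta)\min(x,x^3/\delta^2)\leq3\max(x,\delta)\,\Omega(x).
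\]
If $n\geq2$ we use $b_i\leq4ka_*$ to get
\[
\sum_i\ell(b_i)\leq2k(4k)^3\min(a_*^2,a_*^3/\delta)\leq\Omega(a_*).
\]
If $n=1$ then $j\geq2$ and $b_i\leq4c$, so $\ell(b_i)\leq6\max(b_i,\delta)\Omega(b_i)\leq\Omega(b_i)$. In both cases $\Sigma\geq0$.

Now suppose that $a_*>c$. Put $g(x)=(\theta(-x)-1)(x^2+x)$ for $x\geq0$. By \eqref{eq:psi} and \eqref{eq:Sigma}, $\Sigma\geq\Sigma_0-C\delta$, where $C$ does not depend on $\delta$ and
\[
\Sigma_0=2(b-a)^2-b^2+(j-1)b+(n-1)a+(k-2)\sum_ig(a_i).
\]
It suffices to bound $\Sigma_0$ below by a positive constant independent of $\delta$. We have
\begin{equation}\label{eq:g}
g(x)\geq x^2\qquad\text{and}\qquad x+g(x)\geq4x^2+x/5 .
\end{equation}
Indeed, $g(x)=4(x^2+x)$ for $x\geq4/5$. For $x\leq4/5$ we have $g(x)=x^2(1+x)/(1-x)$, and so
\[
x+g(x)-4x^2=\frac{x(1-4x+5x^2)}{1-x}\geq\frac x5 .
\]
Note also that $2(b-a)^2-b^2\geq-2a^2$.

If $n\geq2$ then $2a^2\leq4(n-1)\sum a_i^2$ and $k-2\geq n-1$, so \eqref{eq:g} gives $\Sigma_0\geq a/5\geq c/5$. If $n=1$ and $b\leq1$ then $\Sigma_0\geq g(a)\geq c^2$. If $n=1$ and $b>1$ then $\Sigma_0\geq1-2a^2+g(a)\geq1-a+2a^2\geq7/8$.
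\end{proof}

We will apply $\phi$ to a part $\eta$ of the error $z$. Given a decomposition $z=\xi+\eta$, define
\[
W=B\xi,\qquad w=\norm W_2^2/\nu,\qquad\kappa=\big(\norm{\phi(\eta)}_1/\nu\big)^{1/2}.
\]
Note that $\norm\eta_2\leq\kappa\nu^{1/2}\leq C\norm\eta_2$.

\begin{prop}\label{prop:potential}
Suppose that on $[s_1,s_2]$ the function $\eta$ has no jumps and satisfies $\dot\eta=-Bz+\rho$. Suppose also that each vertex $v$ is either deleted at rate $y_v$, or has a weight satisfying $\dot q_v=-y_vq_v$. Then
\[
\kappa(s_2)\leq\kappa(s_1)+C\int_{s_1}^{s_2}\Big(w^{1/2}+\nu^{-1/2}\norm{\xi\eta}_2+\nu^{-1/2}\norm\rho_2\Big)\,\mathrm ds .
\]
\end{prop}

\begin{proof}
Multiply \eqref{eq:edge}, applied to $(\eta_v)_{v\in e}$, by $q_e/d$ and sum over the edges. This gives
\[
-\sum_vq_v\big[y_v\phi(\eta_v)+\phi'(\eta_v)(B\eta)_v\big]\leq(k-2)\sum_vq_vy_v\theta(\eta_v)\phi(\eta_v).
\]
Since $y=1+\eta+\xi$, we have $y\theta(\eta)\leq1+5|\xi|$. Hence $\Phi=\norm{\phi(\eta)}_1$ satisfies
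\[
\Phi'\leq(k-1)\Phi+C\norm\eta_2\big(\norm W_2+\norm{\xi\eta}_2+\norm\rho_2\big),
\]
where one unit of the coefficient $k-1$ comes from the normalization by $p$. As $\nu'=(k-1)\nu$, the first term cancels in the derivative of $\kappa^2=\Phi/\nu$. The claim follows from $\norm\eta_2\leq\kappa\nu^{1/2}$.
\end{proof}

\section{Early fluctuations}\label{sec:early}

In this section we follow the process until time $U$. The errors $z$ have their natural size $\nu^{1/2}$, and the point is that $Bz$ is smaller.

\begin{prop}\label{prop:early}
For $0\leq s\leq U$ we have $\norm z_m\leq C_U\nu^{1/2}$ for every $m$, and $\norm\one_1\leq1+C_U\nu^{1/2}$. At time $U$,
\[
\norm{Bz}_2^2\leq C\nu/U .
\]
\end{prop}

On $[0,U]$ we have $y\leq2e^{(k-1)U}$, so $B$ has norm at most $C_U$ on every $\ell^m$. For even $m$, inequalities \eqref{eq:taylor} and \eqref{eq:drift} and Young's inequality give
\[
\frac{\mathrm d}{\mathrm ds}\E\sum_vz_v^m\leq C_U\,\E\sum_vz_v^m+C_UN\nu^{m/2}.
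\]
Initially $|z_v|\leq\gamma\nu_0^{1/2}$. The bound on $\norm z_m$ follows from Gr\"onwall's inequality, and the bound on $\norm\one_1$ then follows from \eqref{eq:mass}.

For the last assertion we show that, to leading order, $B^jz$ evolves as though $B$ were constant.

\begin{clm}\label{clm:frozen}
For $s\leq U$ and all $j\geq1$,
\begin{gather}
\norm{\mD(B^jz)+B^{j+1}z}_2\leq C_U^j\nu,\label{eq:frozen drift}\\
\E\,\frac1d\sum_f\sum_{v\notin f}\big(\Delta_f(B^jz)_v+(B^{j+1}\one_f)_v\big)^2\leq C_U^jN\nu^2.\label{eq:frozen jump}
\end{gather}
\end{clm}

\begin{proof}
Give each walk $\omega$ of length $j$ from $v$ the weight $d^{-j}$. Let $S_\omega$ be its support and $v_j$ its last vertex. Then $(B^jz)_v$ is the weighted sum of $z_{v_j}$, and the total weight is at most $C_U^j$. Call $\omega$ \termdefine{degenerate} if $|S_\omega|<j(k-1)+1$. Some edge of a degenerate walk contains two previously seen vertices, so the degenerate walks have total weight at most $C_U^j\nu$. Similarly, if $v\notin f$ then the walks whose support meets $f$ have total weight at most $C_U^j\nu$.

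Let $\lambda_\omega$ be the rate of selection of edges that meet $S_\omega$ and avoid $v$. Then
\[
\mD(B^jz)_v=d^{-j}\sum_\omega\Big[\big(j(k-1)-\lambda_\omega\big)z_{v_j}+\dot y_{v_j}+\frac1d\sum_{f\cap S_\omega=\emptyset}\Delta_fy_{v_j}\Big].
\]
At most $C_Ujd$ edges meet $S_\omega$, and each jump is at most $k\nu$ in size. So by \eqref{eq:drift} the last two terms in the bracket sum to $-(Bz)_{v_j}\pm C_Uj\nu$. If $\omega$ is not degenerate, then \eqref{eq:hit} gives $j(k-1)-\lambda_\omega=-z(S_\omega\setminus v)\pm Cj^2\nu$, and we use $|z_xz_{v_j}|\leq z_x^2+z_{v_j}^2$. If $\omega$ is degenerate, we use $|j(k-1)-\lambda_\omega|\leq C_Uj$ and $|z_{v_j}|\leq1+z_{v_j}^2$. Altogether
\[
|\mD(B^jz)+B^{j+1}z|\leq C_U^j\Big(\nu+\sum_{i=0}^jB^i(z^2)\Big).
\]
As $\norm z_4^2\leq C_U\nu$, this proves \eqref{eq:frozen drift}.

For the jumps, set $\Delta_fy_u=0$ for $u\in f$, and let $E_f=\Delta_fy+B\one_f$. At most $k^2L$ edges meet $f$ in two or more vertices, so $|E_f|_1\leq C\nu$. For $v\notin f$,
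\[
\Delta_f(B^jz)_v+(B^{j+1}\one_f)_v=(B^jE_f)_v-d^{-j}\sum_{\omega:\,S_\omega\cap f\neq\emptyset}(z_{v_j}+\Delta_fy_{v_j}).
\]
The first term has squared $\ell^2$ norm at most $C_U^j\nu^2$, and there are at most $C_UNd$ edges $f$. By Cauchy--Schwarz, the square of the second term is at most
\[
C_U^j\nu\,d^{-j}\sum_{\omega:\,S_\omega\cap f\neq\emptyset}(z_{v_j}^2+\nu^2).
\]
Each walk appears for at most $C_Ujd$ edges $f$. Summing over $f$ and $v$ and using $\norm z_2^2\leq C_U\nu$ gives \eqref{eq:frozen jump}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:early}]
It remains to bound $Bz$ at time $U$. Write $u=U-s$ and define
\[
Y=Be^{-uB}z,\qquad h(\lambda)=\lambda^2e^{-u\lambda}.
\]
Thus $Y=Bz$ at time $U$, and $\norm Y_m\leq C_U\nu^{1/2}$ throughout. Expand the exponential and apply Claim \ref{clm:frozen} to each term. The main terms of the drift cancel against the derivatives of the coefficients, so $\norm{\mD Y}_2\leq C_U\nu$. Also
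\[
\E\sum_v\mQ Y_v\leq2\,\E\,\frac1d\sum_f|h(B)\one_f|_2^2+C_UN\nu^2 .
\]
Since $d^{-1}\sum_f\one_f\one_f^{\mathsf T}=I+B+\diag(z)$,
\[
\frac1d\sum_f|h(B)\one_f|_2^2=\tr\big[h(B)^2(I+B)\big]+\sum_vz_v\,|h(B)\one_{\{v\}}|_2^2 .
\]
Here $|h(B)\one_{\{v\}}|_2^2\leq C_U|B\one_{\{v\}}|_2^2\leq C_U\nu$. Every eigenvalue $\lambda$ of $B$ satisfies $1+\lambda\leq2ke^{kU}$, and hence
\[
h(\lambda)^2(1+\lambda)=\lambda^4e^{2u}\,(1+\lambda)e^{-2u(1+\lambda)}\leq\lambda^4e^{2u}\min(1/u,\,2ke^{kU}).
\]
The factor $1+\lambda$ is the source of our gain: the directions that are amplified most receive the least noise.

We now apply \eqref{eq:generator} to $Y^2$. Using Lemma \ref{lem:trace} and $\norm{zY^2}_1\leq C_U\nu^{3/2}$, we get
\[
\frac{\mathrm d}{\mathrm ds}\E\sum_vY_v^2\leq-\E\sum_vY_v^2+CN\nu_0\,e^{2u}\min(1/u,\,2ke^{kU})+C_UN\nu_0^{3/2}.
\]
Initially $\sum_vY_v^2\leq C_U\gamma^2N\nu_0$. As $\gamma$ and $\nu_0$ are small in terms of $U$, at time $U$ we have
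\[
\E\sum_vY_v^2\leq N\nu_0\Big(1+C\int_0^Ue^u\min(1/u,\,2ke^{kU})\,\mathrm du\Big)\leq CN\nu_0\,\frac{e^U}U .
\]
This completes the proof, because $Np\nu=N\nu_0e^{(k-2)U}\geq N\nu_0e^U$ at time $U$.
\end{proof}

\section{Removing the noise}\label{sec:noise}

For $U\leq s\leq s_K$ and $v\in V_s$ define
\[
\eta_v(s)=\int_U^s\mD y_v\,\mathrm ds',\qquad\xi_v=z_v-\eta_v .
\]
Thus $\eta$ starts at zero and has no jumps, while $\mD\xi=0$ and $\Delta_f\xi=\Delta_fy$. We think of $\xi$ as the noise. It has size $\nu^{1/2}$, but it drives $\eta$ only through the smaller quantity $W=B\xi$.

\begin{prop}\label{prop:noise}
For $U\leq s\leq s_K$ and every $m$,
\[
\norm\one_1\leq1+C_U\nu^{1/2},\qquad\norm\xi_m\leq C_U\nu^{1/2},\qquad\kappa,\ w^{1/2}\leq CU^{-1/2}+C_U\nu^{1/4}.
\]
In particular, $\norm z_2\leq C_U\nu^{1/2}$ throughout $[0,s_K]$.
\end{prop}

\begin{proof}
We prove the bounds on any interval starting at $U$ on which $\norm\one_1\leq2$ and $\kappa\leq1$. Since $U$ and $K$ are large and $\nu\leq1/K$, the bounds imply that these two inequalities are strict. By continuity they then hold up to time $s_K$.

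We begin with $\xi$. For even $m$, inequalities \eqref{eq:taylor} and \eqref{eq:drift} and Young's inequality give
\[
\mD(\xi^m)\leq\tfrac12\xi^m+C\nu^{m/2}(1+By)^{m/2}.
\]
By Lemma \ref{lem:moments}, the derivative of $\E\sum\xi_v^m$ is at most $\frac12\E\sum\xi_v^m+CNp\nu^{m/2}$. The function $p\nu^{m/2}$ grows exponentially at rate at least $1$, and $\xi=z$ at time $U$. So Proposition \ref{prop:early} gives $\norm\xi_m\leq C_U\nu^{1/2}$.

As $\kappa\leq1$, it follows that $\norm z_2\leq C_U\nu^{1/2}$. The bound on $\norm\one_1$ now follows from \eqref{eq:mass}. Interpolating between $\norm z_2$ and $\norm z_6\leq C$, we also get
\begin{equation}\label{eq:L3}
\norm z_3,\ \norm\eta_3\leq C_U\nu^{1/4}.
\end{equation}

Next we consider $W_v=d^{-1}\sum_{e\ni v}\xi(e\setminus v)$. For $f\not\ni v$,
\begin{equation}\label{eq:W jump}
\Delta_fW_v=-\frac1d\sum_{\substack{e\ni v\\e\cap f\neq\emptyset}}\xi(e\setminus v)+\frac1d\sum_{\substack{e\ni v\\e\cap f=\emptyset}}\ \sum_{u\in e\setminus v}\Delta_fy_u .
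\end{equation}
Using \eqref{eq:hit} and $\dot\xi_u=-d^{-1}\sum_{f\not\ni u}\Delta_fy_u$, we obtain
\[
\mD W_v=-\frac1d\sum_{e\ni v}\xi(e\setminus v)\big(z(e\setminus v)\pm k^2\nu\big)-\frac1{d^2}\sum_{e\ni v}\ \sum_{u\in e\setminus v}\ \sum_{\substack{f\not\ni u\\f\cap e\neq\emptyset}}\Delta_fy_u .
\]
By Cauchy--Schwarz and $|\Delta_fy_u|\leq k\nu$,
\[
|\mD W|\leq C\,(B\xi^2)^{1/2}(Bz^2)^{1/2}+C\nu\,(B|\xi|+y^2+By).
\]
H\"older's inequality and Lemma \ref{lem:moments} give
\begin{equation}\label{eq:product}
\norm{(B\xi^2)^{1/2}(Bz^2)^{1/2}}_2\leq\norm{B\xi^2}_5^{1/2}\,\norm{Bz^2}_{5/4}^{1/2}\leq C\norm\xi_{12}\norm z_3 .
\end{equation}
Hence $\norm{\mD W}_2\leq C_U\nu^{3/4}$.

We turn to $\mQ W$. The first sum in \eqref{eq:W jump} has at most $kL$ terms. So it contributes to $\mQ W_v$ at most
\[
\frac{C\nu}d\sum_{e\ni v}\xi(e\setminus v)^2\,y(e\setminus v)\leq C\nu\,(B\xi^4)_v^{1/2}(By^2)_v^{1/2},
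\]
and the norm $\norm\cdot_1$ of this function is at most $C_U\nu^2$. The second term in \eqref{eq:W jump} is at most $(B^2\one_f)_v$ in absolute value. Since $(B^4)_{xx}\leq\nu(B^3\one)_x$,
\[
\frac1d\sum_f|B^2\one_f|_2^2\leq k\sum_xy_x(B^4)_{xx}\leq k\tr B^4+k\nu\sum_x|z_x|(B^3\one)_x .
\]
By Lemmas \ref{lem:moments} and \ref{lem:trace}, and as $\nu_0/p\leq p\nu$, we conclude that $\norm{\mQ W}_1\leq Cp\nu+C_U\nu^{3/2}$.

We have $w=\E\sum W_v^2/(Np\nu)$, and $p\nu$ grows at rate $k-2\geq1$. So \eqref{eq:generator} gives
\begin{equation}\label{eq:w}
w'\leq-w+2w^{1/2}\nu^{-1/2}\norm{\mD W}_2+\nu^{-1}\norm{\mQ W}_1\leq-\tfrac12w+Ce^{-s}+C_U\nu^{1/2}.
\end{equation}
By Proposition \ref{prop:early} we have $w(U)\leq C/U$. Therefore
\[
w(s)\leq CU^{-1}e^{-(s-U)/2}+C_U\nu^{1/2}.
\]

Finally, $\norm{\xi\eta}_2\leq\norm\xi_6\norm\eta_3\leq C_U\nu^{3/4}$ and $\norm\rho_2\leq C\nu$. As $\kappa(U)=0$, Proposition \ref{prop:potential} gives $\kappa\leq CU^{-1/2}+C_U\nu^{1/4}$.
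\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codegree}]
Fix $U$, $K$ and $\gamma$ in terms of $k$. If $L/D$ is small enough, Proposition \ref{prop:noise} gives
\[
\E Z(H)\leq\E|V_{s_K}|\leq2Np_K=2N(KL/D)^{1/(k-1)}.
\]
Otherwise the trivial bound $Z(H)\leq N$ suffices.
\end{proof}

\section{Random greedy matching on a tree}\label{sec:tree}

From now on we assume the hypotheses of Theorem \ref{thm:main}, so $L$ is fixed and $D\to\infty$. We also fix $\varepsilon\in(0,1/2)$. We allow $C$, $C_U$, and the choices of $U$ and $K$, to depend on $L$ and $\varepsilon$. At time $s_K$ the predicted degree is the constant $LK$. We first show that $G_{s_K}$ is close to a hypergraph with bounded degree and large girth. By a \termdefine{cycle} we mean a closed walk of length at least $2$ with no repeated vertices or edges.

\begin{lem}\label{lem:clean}
There is a constant $\Gamma=\Gamma(k,L,K)$ such that the following holds for every fixed $g$, once $D$ is large enough. By deleting edges from $G_{s_K}$ one can obtain a hypergraph $G$ on $V_{s_K}$ with maximum degree at most $\Gamma$ and no cycle of length at most $g$. The expected number of deleted edges is at most $K^{-8}Np_K$.
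\end{lem}

\begin{proof}
First delete the edges that meet a vertex of degree greater than $\Gamma$. By Lemma \ref{lem:moments} their expected number is at most $C(LK)^2Np_K/\Gamma$. Choose $\Gamma$ so that this is at most $K^{-8}Np_K/2$. It now suffices to find a set of vertices that meets every cycle of length at most $g$ and whose expected size is an arbitrarily small multiple of $Np_K$. Deleting the edges at these vertices costs at most $\Gamma$ edges per vertex.

Let $K'\geq K$ be a large constant, let $s'$ be the time at which $\nu=1/K'$, and let $p'=p(s')$. Put $\alpha=1/(2kg)$. Call $v\in V_{s'}$ \termdefine{slow} if $\int_0^{s'}(-z_v-\alpha)_+\,\mathrm ds\geq1$. Since $(-z-\alpha)_+\leq z^2/\alpha$, Proposition \ref{prop:noise} bounds the expected number of slow vertices by
\[
\frac{C_U}\alpha\int_0^{s'}Np\nu\,\mathrm ds\leq\frac{C_UNp'}{\alpha K'}\leq\frac{C_U}{\alpha\sqrt{K'}}\,Np_K .
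\]
This is as small as we need if $K'$ is large.

Fix a set $S$ of at most $kg$ vertices, and let $\lambda_S$ be the rate of selection of edges that meet $S$. The process $\one[S\subseteq V_s]\exp(\int_0^s\lambda_S)$ is a martingale. If $S\subseteq V_{s'}$ and $S$ contains no slow vertex, then \eqref{eq:hit} gives $\int_0^{s'}\lambda_S\geq(1-\alpha)|S|s'-O(1)$. So this event has probability $O(p'^{\,|S|-1/2})$.

Call a set of $\ell$ edges an \termdefine{obstruction} if either $\ell=2$ and the edges share at least two vertices, or $3\leq\ell\leq g$ and the edges form a cycle whose support has $(k-1)\ell$ vertices. A shortest cycle of a hypergraph, if its length is at most $g$, is an obstruction. The hypergraph $H$ has $O(ND^{\ell-1})$ obstructions with $\ell$ edges. Each has at least $(k-1)(\ell-1)+2$ vertices, because $k\geq3$ and edges are not repeated. So the expected number of them that lie in $G_{s'}$ and contain no slow vertex is
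\[
O\big(N(Dp'^{\,k-1})^{\ell-1}p'^{\,3/2}\big)=O(Np'^{\,3/2})=o(Np_K).
\]
Take the slow vertices, together with one vertex from each such obstruction. After the edges at these vertices are deleted no obstruction remains, and hence no cycle of length at most $g$.
\end{proof}

Fix such a hypergraph $G$. Its \termdefine{universal cover} is the hypergraph whose incidence graph is the universal cover of the incidence graph of $G$. Give the edges of the cover independent uniform priorities in $[0,1]$, and run the greedy algorithm in order of priority. This is well defined, since the degrees are bounded and so almost surely there is no infinite path of decreasing priorities.

Let $q_v(t)$ be the probability that a lift of $v$ is uncovered at time $t$. For $e\ni v$, let $q_{v\to e}(t)$ be the same probability when the incident lift of $e$ is deleted. Let $r_{e\to v}(t)$ be the same probability when all the \textit{other} edges at the lift of $v$ are deleted. As long as a vertex is uncovered, the branches at that vertex do not interact. Hence
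\[
q_v=\prod_{e\ni v}r_{e\to v},\qquad q_{v\to e}=\frac{q_v}{r_{e\to v}},\qquad r_{e\to v}(t)=1-\int_0^t\prod_{u\in e\setminus v}q_{u\to e}(t')\,\mathrm dt'.
\]
Put $q_e=\prod_{u\in e}q_{u\to e}$. For $t<1$ these identities give
\begin{equation}\label{eq:cavity}
\frac{\mathrm d}{\mathrm dt}\log r_{e\to v}=-\frac{q_e}{q_v},\qquad\frac{\mathrm dq_v}{\mathrm dt}=-\sum_{e\ni v}q_e .
\end{equation}

We use these weights to continue the analysis beyond $s_K$. Relate $s\geq s_K$ to $t$ by $\mathrm ds=d\,\mathrm dt$, with $t=0$ at $s_K$. Then $p$, $d$ and $\nu$ keep their definitions, and
\begin{equation}\label{eq:d(t)}
1/d=1/(LK)+(k-1)t .
\end{equation}
In particular $\nu\leq kL$. Define $y$, $z$, $B$, the norms and $M$ as in Section \ref{sec:setup}, using the weighted hypergraph $G$. All weights equal $1$ at $t=0$, and the only remaining randomness is the history up to time $s_K$.

\begin{prop}\label{prop:tree}
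For $0\leq t\leq1-\varepsilon$ and large enough $D$,
\[
\norm z_2,\ \E|M-1|\leq CU^{-1/2}+C_UK^{-1/(6k)}.
\]
\end{prop}

\begin{proof}
Dots denote derivatives in $s$. Put $\sigma_e=\sum_{u\in e}q_e/q_u$. By \eqref{eq:cavity},
\[
\dot q_v=-y_vq_v,\qquad\frac{\mathrm d}{\mathrm ds}\log\frac{q_e}{q_v}=-y(e\setminus v)+\frac{\sigma_e}d .
\]
Therefore
\[
\dot y=-Bz+\rho,\qquad\text{where now}\quad\rho_v=\frac1{d^2q_v}\sum_{e\ni v}q_e\sigma_e\geq0 .
\]
We have $r_{e\to v}\geq1-t\geq\varepsilon$, so $q_e/q_u\leq\varepsilon^{-2}q_x$ for all distinct $u,x\in e$. Regarding $q$ as a function on the vertices with values in $[0,1]$, we get
\begin{equation}\label{eq:rho}
\sigma_e\leq Cq(e)\leq C,\qquad\rho\leq C\nu(yq+Bq)\leq C\nu y .
\end{equation}

Keep $\xi$ fixed at its value at time $s_K$, and let $\eta=z-\xi$. Then $\dot\eta=-Bz+\rho$, so Proposition \ref{prop:potential} applies.

We first check the initial conditions. Let $y^\circ$ and $B^\circ$ refer to $G_{s_K}$, before the deletions. Then $0\leq y^\circ-y\leq y^\circ$ and $\norm{y^\circ-y}_1\leq kK^{-8}$. Interpolating with $\norm{y^\circ}_3\leq C$ gives $\norm{y^\circ-y}_2\leq CK^{-2}$. By Cauchy--Schwarz, $|B^\circ\xi-B\xi|^2\leq C(y^\circ-y)B^\circ\xi^2$, so $\norm{B^\circ\xi-B\xi}_2\leq C_UK^{-1}$. Thus Proposition \ref{prop:noise} implies that at $t=0$
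\begin{equation}\label{eq:initial}
\kappa,\ w^{1/2}\leq CU^{-1/2}+C_UK^{-1/4}.
\end{equation}

As before, by continuity we may work on an interval on which $\norm\one_1\leq2$ and $\kappa\leq1$. Since $\dot y\leq Cy$, the proof of Lemma \ref{lem:moments} applies, and both of its conclusions remain valid. The weights decrease, and $p_K/p=(K\nu)^{1/(k-1)}$. So for $m\geq2$,
\begin{equation}\label{eq:xi tree}
\norm\xi_m\leq C_UK^{-1/2}(p_K/p)^{1/m}\leq C_U(\nu/K)^{1/4}\leq C_U\nu^{1/2}.
\end{equation}
Hence $\norm z_2\leq C_U\nu^{1/2}$, and \eqref{eq:L3} remains valid. Next,
\[
\dot W_v=-\frac1{dq_v}\sum_{e\ni v}q_e\,\xi(e\setminus v)\big(z(e\setminus v)-\sigma_e/d\big).
\]
By \eqref{eq:L3}, \eqref{eq:product}, \eqref{eq:rho} and \eqref{eq:xi tree},
\[
\norm{\dot W}_2,\ \norm{\xi\eta}_2\leq C_U\nu^{1/2}K^{-1/4}.
\]
As in \eqref{eq:w}, this gives $w'\leq-\frac12w+C_UK^{-1/2}$. The interval has length at most $C\log K$ in the variable $s$. So by \eqref{eq:initial},
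\begin{equation}\label{eq:forcing}
\int\big(w^{1/2}+\nu^{-1/2}\norm{\xi\eta}_2\big)\,\mathrm ds\leq CU^{-1/2}+C_UK^{-1/4}\log K .
\end{equation}

It remains to bound the contribution of $\rho$. Let $s_1$ be the time at which $\nu=K^{-1/2}$. Before $s_1$ we use $\norm\rho_2\leq C\nu$, which contributes at most $CK^{-1/4}$ to $\int\nu^{-1/2}\norm\rho_2\,\mathrm ds$. After $s_1$ we use the fact that the weights are small. Let $R=\E\sum_vq_v^4$. At each vertex either $y\geq3/4$ or $z^2\geq1/16$, so
\[
R'=-4\,\E\sum_vq_v^4y_v\leq-3R+48\,\E\sum_vq_vz_v^2\leq-3R+C_UNp\nu .
\]
Put $\lambda=p_K/p(s_1)=K^{1/(2(k-1))}$, and note that $\lambda^2\leq K^{1/2}$. As $p\nu$ is increasing,
\[
R(s_1)\leq2Np_K\lambda^{-3}+C_UNp_K\lambda^{-1}K^{-1/2}\leq C_UNp_K\lambda^{-3}.
\]
For $s\geq s_1$ we have $R(s)\leq R(s_1)$ and $p\geq p_K/(C\lambda^2)$. Therefore $\norm q_3^3=R/(Np)\leq C_U/\lambda$. By \eqref{eq:rho}, $\norm\rho_2\leq C\nu\norm q_3\leq C_U\nu K^{-1/(6k)}$. Since $\int\nu^{1/2}\,\mathrm ds\leq C$, we can combine this with \eqref{eq:initial}, \eqref{eq:forcing} and Proposition \ref{prop:potential} to get
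\[
\kappa\leq CU^{-1/2}+C_UK^{-1/(6k)}.
\]

Now $\norm z_2\leq\kappa\nu^{1/2}+C_U(\nu/K)^{1/4}$. Together with Proposition \ref{prop:noise}, this shows that both $\norm z_2$ and $\int_0^s\norm z_2\,\mathrm ds'$ are at most $CU^{-1/2}+C_UK^{-1/(6k)}$. Finally,
\[
M(s)=1-\int_0^s\frac1{Np}\sum_vq_vz_v\,\mathrm ds'+J,
\]
where $J$ is a martingale stopped at time $s_K$. Before $s_K$ the jumps of $M$ have size $k/(Np)$ and occur at rate $\sum_vy_v/k$. So $\E J^2\leq C/(Np_K)$, which tends to $0$ because $N\geq D/L$. This proves the bound on $\E|M-1|$. In particular $\norm\one_1<2$ and $\kappa<1$, which justifies the continuity argument.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to compare the algorithm on $G_{s_K}$ with the algorithm on the universal cover of $G$. The \termdefine{greedy independent set} of a graph, with respect to an order of its vertices, consists of the vertices that have no earlier neighbor in the set. The following is the vertex-deletion case of a theorem of Censor-Hillel, Haramaty and Karnin.

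\begin{thm}[{\cite[Theorem 1]{CHK}}]\label{thm:CHK}
Let $F$ be a finite graph and $x$ a vertex of $F$. Order the vertices of $F$ uniformly at random. The symmetric difference of the greedy independent sets of $F$ and $F-x$ has expected size at most $1$.
\end{thm}

Write $p_*=((k-1)D)^{-1/(k-1)}$, and note that $p_K\leq C\sqrt K\,p_*$. Given $\varepsilon$, choose $U$ and then $K\geq1/\varepsilon$ so that the bound in Proposition \ref{prop:tree} is at most $\varepsilon$ and $K^{-8}p_K\leq\varepsilon p_*$. Let $\Gamma$ be as in Lemma \ref{lem:clean}. Choose $r$ with $(k\Gamma)^{r+1}/(r+1)!\leq K^{-8}$, and apply the lemma with $g=2r+2$.

Condition on the history up to time $s_K$. The rest of the process is the random greedy algorithm on $G_{s_K}$, which we implement with independent uniform priorities. Use the same priorities for $G$. A greedy matching is a greedy independent set in the line graph. So by applying Theorem \ref{thm:CHK} once for each deleted edge, and then averaging over the history, we get
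\begin{equation}\label{eq:final 1}
\E|Z(H)-Z(G)|\leq kK^{-8}Np_K\leq k\varepsilon Np_* .
\end{equation}

For $v\in V_{s_K}$, run the algorithm only on those edges of $G$ that lie on walks of length at most $r$ from $v$. Let $I_v$ indicate that $v$ is left uncovered. This agrees with the outcome for $v$ in $G$ unless some path of $r+1$ edges starting at $v$ has decreasing priorities. The probability of that is at most $(k\Gamma)^{r+1}/(r+1)!\leq K^{-8}$.

The same is true in the universal cover. As $G$ has no cycle of length at most $g$, the edges used to define $I_v$ form the same hypergraph in $G$ and in the cover. Hence the conditional expectation of $I_v$ is $q_v(1)\pm K^{-8}$. Each $I_v$ is conditionally independent of all but a bounded number of the others, so $\sum_vI_v$ has conditional variance $O(|V_{s_K}|)$. Since $\E|V_{s_K}|\leq2Np_K$ and $Np_*\to\infty$,
\begin{equation}\label{eq:final 2}
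\E\Big|Z(G)-\sum_vq_v(1)\Big|\leq4K^{-8}Np_K+O\big(\sqrt{Np_K}\big)\leq5\varepsilon Np_* .
\end{equation}

Now evaluate $p$, $d$ and $y$ at $t=1-\varepsilon$. By \eqref{eq:d(t)} we have $d\leq1$ and $p=(1\pm\varepsilon)p_*$. The edge weights $q_e$ are decreasing, so \eqref{eq:cavity} gives
\[
0\leq q_v(1-\varepsilon)-q_v(1)\leq\varepsilon\,d\,y_v\,q_v(1-\varepsilon).
\]
By Proposition \ref{prop:tree}, $\norm y_1\leq3$ and $\E|\sum_vq_v(1-\varepsilon)-Np|\leq\varepsilon Np$. Therefore
\begin{equation}\label{eq:final 3}
\E\Big|\sum_vq_v(1)-Np_*\Big|\leq4\varepsilon Np+\varepsilon Np_*\leq7\varepsilon Np_* .
\end{equation}
Adding \eqref{eq:final 1}, \eqref{eq:final 2} and \eqref{eq:final 3}, we find that
\[
\E|Z(H)-Np_*|\leq(k+12)\varepsilon Np_*
\]
for all large $D$. Since $\varepsilon$ was arbitrary, the theorem follows. \qed

\section{Concluding remarks}\label{sec:conclusion}

\begin{itemize}
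\item For $k=3$ the condition on the degrees in Theorem \ref{thm:main} is of the right order. Let $m=\lceil3\sqrt n\,\rceil$. Color the edges of $K_{n,n}$ properly with $n+m$ colors, so that the sizes of the color classes differ by at most one. The triples (left vertex, right vertex, color) form a linear hypergraph with degrees $n+O(\sqrt n)$. Every matching misses at least $m$ vertices, whereas the formula would give $(3/\sqrt2+o(1))\sqrt n$.

\item We have determined the constant only for bounded codegrees. When $L$ grows, Theorem \ref{thm:codegree} is tight because of repeated edges. It does not capture the improvement that occurs when the codegrees themselves decay during the process, as in the removal processes of \cite{JK}. It would be interesting to know how fast $L$ may grow in Theorem \ref{thm:main}.

\item Our proof gives no useful rate of convergence. For $k=3$, the factor $1/U$ in Proposition \ref{prop:early} suggests that in the worst case the relative error is as large as a negative power of $\log D$. We have not proved this.

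\item Luria and Simkin \cite{LS} also considered the random greedy algorithm on the classical board, where the diagonals have different lengths. That hypergraph is far from regular, and its analysis remains open. Lemma \ref{lem:edge} compares the process with a regular trajectory, and a version for irregular trajectories would be a natural first step.
\end{itemize}

\end{document}
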